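# The equivariant Main Conjecture for totally real fields, with uniqueness and without $\mu=0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. We prove the equivariant Main Conjecture of Ritter and Weiss for every totally real one-dimensional $p$-adic Lie extension containing the cyclotomic $\mathbb Z_p$-extension. Nothing is assumed about the $\mu$-invariant or the Galois group. We also prove the uniqueness assertion of the conjecture, by showing that $SK_1$ of the total ring of fractions of the Iwasawa algebra vanishes. It follows that the minus part of the Main Conjecture of Mejías Gil always holds, with uniqueness. Finally, we deduce the minus $p$-part of the equivariant Tamagawa Number Conjecture for all Galois CM extensions from its known abelian case.

## Introduction

Wiles's theorem [Wi1] relates $p$-adic $L$-functions of totally real fields to Iwasawa modules one character at a time. Ritter and Weiss [RW1] conjectured a refinement which treats all characters of a Galois group $\mathcal G$ together. It predicts that the $p$-adic $L$-functions form the reduced norm of a unique *zeta element* in $K_1(\mathcal Q(\mathcal G))$, and that the boundary of this element is the class of a canonical arithmetic complex.

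Ritter and Weiss [RW2] and Kakde [Kak] proved that a zeta element exists if Iwasawa's $\mu$-invariant vanishes. Without that hypothesis, Johnston and Nickel first treated certain hybrid Iwasawa algebras [JN1]. They later used the work of Dasgupta and Kakde [DK] to cover all groups with an abelian Sylow $p$-subgroup [JN2].

Uniqueness is equivalent to $SK_1(\mathcal Q(\mathcal G))=0$, a case of a conjecture of Suslin. Lau [La] reduced it to pro-$p$ groups with unramified coefficients. The recent preprint [RW3] makes partial progress on the resulting division algebras and leaves the question open.

Mejías Gil [MG] formulated a Main Conjecture eMC over arbitrary number fields, together with a variant eMC$^u$ which includes uniqueness. He showed that the minus part of eMC is equivalent to the existence assertion of Ritter and Weiss. He thereby established it when $\mu=0$ and when the Sylow $p$-subgroups are abelian. Our aim is to remove these hypotheses and to add uniqueness. The notation in the following statements is explained in chapter 0.

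**Theorem A.** *Let $p$ be odd, and let $L_\infty/K$ be a Galois extension of totally real fields with group $\mathcal G$. Suppose that $K$ is a number field and $L_\infty$ is a finite extension of its cyclotomic $\mathbb Z_p$-extension. Let $S$ be a finite set of places of $K$ containing the archimedean and the ramified ones. Then there is a unique $\zeta_S\in K_1(\mathcal Q(\mathcal G))$ with $\operatorname{nr}(\zeta_S)=\Phi_S$, and it satisfies $\partial(\zeta_S)=[\mathcal T_S^\bullet]$.*

**Theorem B.** *Let $p$ be any prime, and let $\mathcal G$ be a profinite group with a finite normal subgroup $H$ such that $\mathcal G/H\cong\mathbb Z_p$. Then $SK_1(\mathcal Q(\mathcal G))=0$.*

**Theorem C.** *Let $p$ be odd, and let $L$ be a CM field which is finite and Galois over a totally real number field $K$. Then the minus $p$-part of the equivariant Tamagawa Number Conjecture (eTNC) holds for $(h^0(\operatorname{Spec}L),\mathbb Z[\operatorname{Gal}(L/K)])$.*

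The obstacle to existence is the following. The congruences of [RW2] do not need $\mu=0$. They lead to a relation $(u-1)\xi\equiv0$ modulo a trace ideal, where $u$ measures the failure of the conjecture and $\xi$ is a characteristic element. When $\mu>0$, the factor $\xi$ cannot be cancelled.

We therefore adjoin a cyclic extension of degree $p^n$ ramified at a single auxiliary prime. This introduces a new variable. For a suitable prime, the order of vanishing of $\xi$ modulo $p$ in that variable is bounded independently of $n$. Taking $n$ large then allows us to cancel $\xi$ at the original level.

Auxiliary extensions were used by Wiles [Wi2] to avoid trivial zeros, and our use of them is close in spirit to the Taylor–Wiles method. Related "horizontal" towers appear in [KN] and [Ku]. Their primes are subject to a condition on a residual character which cannot always be met, and which we do not need.

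Chapter 0 collects notation and known results. Chapter 1 constructs the auxiliary extension. Chapter 2 treats the congruences and gives a criterion for an element to be the reduced norm of a unit. Existence is proved in chapter 3. Chapter 4, which is independent of the three before it, proves Theorem B. Chapter 5 contains the consequences for [MG], an extension to Lie groups of higher dimension, and Theorem C.

Several questions remain. We prove nothing about the vanishing of $\mu$, about existence for $p=2$, or about uniqueness in higher dimension. The plus part of eMC, which includes algebraicity statements of Stark type, also stays open.

## 0. Notation, conventions and preliminaries

Modules are left modules, and matrices act on row vectors from the right. Cochains are continuous. We write $Z(-)$ for the centre and $G'$ for the commutator subgroup of $G$.

### 0.1. Iwasawa algebras and determinants

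Let $\mathcal G$ and $H$ be as in Theorem B. Put $\Gamma_K=\mathcal G/H$ and fix a topological generator $\gamma_K$. Choose an open central subgroup $\Gamma\cong\mathbb Z_p$ of $\mathcal G$ and write $\Lambda(\Gamma)=\mathbb Z_p[[T]]$. Since $\mathcal G'\subseteq H$, we have $\Gamma\cap\mathcal G'=1$.

We use the following rings:

- the Iwasawa algebra $\Lambda(\mathcal G)=\mathbb Z_p[[\mathcal G]]$;
- its localisation $\Lambda_\bullet(\mathcal G)=\Lambda(\Gamma)_{(p)}\otimes_{\Lambda(\Gamma)}\Lambda(\mathcal G)$;
- the $p$-adic completion $\Lambda_\wedge(\mathcal G)$ of $\Lambda_\bullet(\mathcal G)$;
- the total ring of fractions $\mathcal Q(\mathcal G)=\Lambda_\bullet(\mathcal G)[1/p]$, which is semisimple.

All are semilocal, so classes in their $K_1$-groups are represented by units. If $\gamma\in\mathcal G\setminus H$, then $\gamma-1$ divides $\gamma^{[\mathcal G:\Gamma]}-1$ and is therefore a unit of $\Lambda_\bullet(\mathcal G)$.

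The kernel of the reduced norm $\operatorname{nr}\colon K_1(\mathcal Q(\mathcal G))\to Z(\mathcal Q(\mathcal G))^\times$ is $SK_1(\mathcal Q(\mathcal G))$. The localisation sequence
$$K_1(\Lambda(\mathcal G))\to K_1(\mathcal Q(\mathcal G))\xrightarrow{\partial}K_0(\Lambda(\mathcal G),\mathcal Q(\mathcal G))\to0$$
is exact, the surjectivity of $\partial$ being [Wit, Corollary 3.8].

Let $\chi$ be a $p$-adic Artin character of $\mathcal G$, afforded by $\pi$. For a square matrix $a$ over $\Lambda(\mathcal G)$, let $j_\chi(a)$ be the determinant of its image under $g\mapsto\pi(g)\bar g$, where $\bar g\in\Gamma_K$ is the class of $g$. This is a power series in $\gamma_K-1$. We write $\operatorname{Det}(a)(\chi)$ for its constant term.

Through the reduced norm, $j_\chi$ extends to a homomorphism on $Z(\mathcal Q(\mathcal G))^\times$ with values in quotients of power series. These maps are multiplicative in $\chi$ and jointly injective [RW1, §3].

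For an open subgroup $U$, restriction on centres is defined by $j_\theta(\operatorname{res}_Uz)=j_{\operatorname{ind}\theta}(z)$. It is compatible with restriction on $K_1$. Let $z_U\in\mathcal Q(U^{ab})^\times$ be the image of $\operatorname{res}_Uz$.

For $\xi\in M_d(\Lambda_\bullet(\mathcal G))$, let $\xi_U\in\Lambda_\bullet(U^{ab})$ be the determinant of $\xi$ on $\Lambda_\bullet(U^{ab})\otimes_{\Lambda_\bullet(U)}\Lambda_\bullet(\mathcal G)^d$. If $\xi$ is invertible over $\mathcal Q(\mathcal G)$, then $\xi_U=(\operatorname{nr}\xi)_U$.

We call $\mathcal G$ **$p$-elementary** if $\mathcal G=C\times\mathcal P$, where $\mathcal P$ is pro-$p$ and $C$ is finite cyclic of order prime to $p$.

### 0.2. The conjecture of Ritter and Weiss

**Setting A.** We fix $p$, $L_\infty/K$, $\mathcal G$ and $S$ as in Theorem A. The group $\Gamma_K$ is the Galois group of the cyclotomic $\mathbb Z_p$-extension $K_\infty/K$. We write $G_S$ for the Galois group of the maximal extension $K_S/K$ unramified outside $S$. The cyclotomic character is $\chi_{\rm cyc}=\omega\kappa$, where $\omega$ is the Teichmüller character.

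Let $Y_S$ be the module of $\operatorname{Gal}(K_S/L_\infty)$-coinvariants of the augmentation ideal of $\mathbb Z_p[[G_S]]$. It is finitely generated and of projective dimension at most one over $\Lambda(\mathcal G)$. The complex
$$\mathcal T_S^\bullet=[Y_S\to\Lambda(\mathcal G)],$$
placed in degrees 0 and 1, has as cohomology the $S$-ramified Iwasawa module $X_S$ and $\mathbb Z_p$. Both are torsion, so the complex has a class in $K_0(\Lambda(\mathcal G),\mathcal Q(\mathcal G))$. As in [MG], signs are chosen so that $\partial[a]$ is the class of $\operatorname{coker}(a)$ placed in degree 0.

The element $\Phi_S\in Z(\mathcal Q(\mathcal G))^\times$ is characterised as follows: for every $\chi$, the value of $j_\chi(\Phi_S)$ at $\gamma_K=\kappa(\gamma_K)^s$ is $L_{p,S}(\chi,1-s)$. The element $\Phi_U=(\Phi_S)_U$ is the Deligne–Ribet pseudomeasure of $L_\infty^{U'}/L_\infty^U$. It lies in $\Lambda_\bullet(U^{ab})$.

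The existence assertion is:

> **RW$(L_\infty/K)$.** There is a $\zeta_S\in K_1(\mathcal Q(\mathcal G))$ with $\operatorname{nr}(\zeta_S)=\Phi_S$ and $\partial(\zeta_S)=[\mathcal T_S^\bullet]$.

We use three known facts. None of them assumes $\mu=0$.

- **(F1)** Both $\Phi_S$ and $[\mathcal T_S^\bullet]$ are compatible with restriction to open subgroups and with quotients by finite normal subgroups. The validity of RW does not depend on $S$. See [RW1, §4] and the appendix to [RW2].
- **(F2)** RW holds if $\mathcal G$ is abelian [JN2].
- **(F3)** RW holds in general if it holds for all extensions with $p$-elementary group [JN2, §10].

A **discrepancy** for $(L_\infty/K,S)$ is an element $u=\Phi_S/\operatorname{nr}(\xi)$, where $\xi\in K_1(\mathcal Q(\mathcal G))$ satisfies $\partial(\xi)=[\mathcal T_S^\bullet]$. The discrepancies form a coset of $\operatorname{nr}(\Lambda(\mathcal G)^\times)$, and RW says that this coset is trivial.

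Fix a lift $\tilde\gamma\in G_S$ of $\gamma_K$. Let $\gamma$ be its image in $\mathcal G$, and let $y\in Y_S$ be the class of $\tilde\gamma-1$.

**Lemma 0.1.** *Setting A. Write $\Lambda=\Lambda(\mathcal G)$. For some $d\ge1$ there is an exact sequence*
$$0\to\Lambda^d\xrightarrow{a}\Lambda^d\to Y_S/\Lambda y\to0,$$
*and $\partial([a][\gamma-1]^{-1})=[\mathcal T_S^\bullet]$.*

*Proof.* The element $y$ maps to the regular element $\gamma-1$. Hence $\Lambda y$ is free, and $\mathcal T_S^\bullet$ has the subcomplex $[\Lambda\xrightarrow{\gamma-1}\Lambda]$ with quotient $(Y_S/\Lambda y)[0]$.

The module $Y_S/\Lambda y$ is torsion and has projective dimension at most one. So the kernel of a surjection $\Lambda^d\to Y_S/\Lambda y$ is projective. This kernel is stably isomorphic to $\Lambda^d$ because $\partial$ is surjective, and therefore isomorphic to it by Krull–Schmidt. The formula follows from additivity. ∎

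## 1. Construction of the auxiliary extension

This chapter contains the new arithmetic input. We construct cyclic $p$-extensions of arbitrarily large degree in which a certain cohomology group in characteristic $p$ does not grow.

**Setting B.** Let $p$ be odd, $K$ a totally real number field, and $S$ a finite set of places containing those above $p\infty$. Let $k$ be a finite field of characteristic $p$ and $\eta\colon G_S\to k^\times$ a totally even character. Put $\Omega=\operatorname{Frac}k[[\Gamma_K]]$ and define
$$\rho\colon G_S\to\Omega^\times,\qquad \rho(g)=\eta(g)\bar g.$$
Set $V=\Omega(\rho)$ and $r=\dim_\Omega H^1(G_S,V)$.

No finite place splits completely in $K_\infty$. Hence $\rho$ has infinite image on the decomposition group of every finite place. In particular $H^0(K_v,V(-1))=0$ for $v\notin S$, so no class can ramify at such a place. Thus $H^1(G_S,V)$ is unchanged when $S$ is enlarged.

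**Proposition 1.1.** *Setting B. For every $n\ge1$ there are a prime $\mathfrak q\notin S$ and a cyclic extension $K'/K$ of degree $p^n$, with group $\Delta$, such that:*

*i) $K'/K$ is totally ramified at $\mathfrak q$ and unramified elsewhere;*

*ii) for every sufficiently large finite set $S'\supseteq S\cup\{\mathfrak q\}$,*
$$\dim_\Omega H^1(G_{S'},V\otimes_\Omega\Omega[\Delta])\le r.$$

The proof makes a Bockstein map injective. The matrix $M(g)$ below represents the associated height pairing, in the sense of [Ne, chapter 11]. We compute directly what we need.

*Proof.* Enlarge $S$ so that the $S$-class group of $K$ is trivial. In this proof, $\omega$ takes values in $\mathbb F_p^\times$.

*Step 1: a matrix-valued function.* The global Euler characteristic formula and Poitou–Tate duality [NSW, chapter VIII] apply to $V$, by passage to the limit over finite quotients of a lattice.

Since $\rho$ is even and non-trivial, $\dim H^2(G_S,V)=r$. By local duality, $H^2(K_v,V)=0$ for all $v\in S$. Therefore the classes in $H^1(G_S,V^*(1))$ which are trivial at every $v\in S$ form a space of dimension $r$.

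Let $b$ be a column of $r$ cocycles representing a basis of this space. Let $x$ be a row of $r$ cocycles representing a basis of $H^1(G_S,V)$. The entries of $b\cup x$ are locally trivial classes in $H^2(G_S,\mu_p)\otimes\Omega$. They vanish because the $S$-class group is trivial. Choose an $r\times r$ matrix $z$ of 1-cochains on $G_S$ with $dz=b\cup x$. Explicitly,
$$z(gh)=z(g)+\omega(g)z(h)-\rho(g)b(g)x(h).\tag{1}$$
For $g\in G_S$ with $\omega(g)=1$ and $\rho(g)\ne1$, put
$$M(g)=z(g)-\frac{b(g)x(g)}{\rho(g)^{-1}-1}\in M_r(\Omega).$$

*Step 2: making $M(g)$ invertible.* Let $N=\ker\rho\cap\ker\chi_{\rm cyc}$. The group $G_S/N$ is abelian and acts non-trivially on the lines $V$ and $V^*(1)$, so its cohomology in both vanishes. Restriction to $N$ is thus injective on both $H^1$-groups. On $N$, the maps $b$ and $x$ are homomorphisms, and it follows that each of $b(N)$ and $x(N)$ spans $\Omega^r$.

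A complex conjugation $\iota$ acts as $1$ on $V$ and as $-1$ on $V^*(1)$. For $h\in N$, the pair $(b,x)$ therefore takes the value $(0,2x(h))$ at $h\iota h\iota^{-1}$, and the value $(2b(h),0)$ at $h\iota h^{-1}\iota^{-1}$. So we can choose $h_i,h_i'\in N$ for $1\le i\le r$ such that:

- $b(h_i)=0$, and the $x(h_i)$ form a basis of $\Omega^r$;
- $x(h_i')=0$, and the $b(h_i')$ form a basis of $\Omega^r$.

By (1), $z(\tau g)=z(\tau)+z(g)$ for $\tau\in N'$ and $g\in G_S$. Also
$$z([h,h'])=b(h')x(h)-b(h)x(h')\qquad(h,h'\in N).$$
For $\sigma\in G_S$, put $\tau_\sigma=\prod_i[\sigma h_i\sigma^{-1},h_i']$. Then $z(\tau_\sigma)=\rho(\sigma)B$, where $B=\sum_ib(h_i')x(h_i)$ is invertible.

Consider the finite extension
$$F=K\big(\mu_{p^n},(\mathcal O_{K,S}^\times)^{1/p^n}\big)\subseteq K_S.$$
It is abelian over $K(\mu_{p^n})$, so $N'$ acts trivially on it. Choose $g_0\in\operatorname{Gal}(K_S/F)$ with $\rho(g_0)\neq1$. Then
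$$M(\tau_\sigma g_0)=M(g_0)+\rho(\sigma)B.$$
The polynomial $\det(M(g_0)+XB)$ is non-zero, and $\rho$ has infinite image. Hence the open set
$$\{g\in\operatorname{Gal}(K_S/F):\ \rho(g)\ne1,\ \det M(g)\neq0\}$$
is non-empty. By Chebotarev's theorem, it contains the Frobenius element $\mathrm{Fr}$ of a place of $K_S$ above some $\mathfrak q\notin S$.

*Step 3: the extension.* Consider the maximal abelian extension of $K$ of conductor dividing $\mathfrak q$ in which every place of $S$ splits completely. Its group is the cokernel of $\mathcal O_{K,S}^\times\to(\mathcal O_K/\mathfrak q)^\times$, and it is totally ramified at $\mathfrak q$. Since $\mathfrak q$ splits completely in $F$, this cyclic group has a quotient $\Delta$ of order $p^n$. This defines $K'$.

Fix a generator of $\Delta$. For $S'\supseteq S\cup\{\mathfrak q\}$, let $\varphi\colon G_{S'}\to\Delta/\Delta^p=\mathbb F_p$ be the resulting character.

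*Step 4: cup product with $\varphi$ is injective on $H^1(G_{S'},V)$.* Suppose that $x\alpha\cup\varphi=dw$, for a column $\alpha\in\Omega^r$ and a cochain $w$ on $G_{S'}$. Then
$$z\alpha\cup\varphi+b\cup w$$
is a column of 2-cocycles with values in $\Omega(1)$. The sum of its local invariants is zero.

At each finite place $v$ we can write $b=d\beta_v$. For $v\in S$ this holds by the choice of $b$. For $v\notin S$ it holds because $b$ is unramified and Frobenius acts non-trivially on $V^*(1)$. Subtracting $d(\beta_v\cup w)$ shows that the local class at $v$ is
$$(z-\beta_v\cup x)\alpha\cup\varphi.$$
The first factor is a 1-cocycle, and it is unramified if $v\notin S$.

This class vanishes for $v\in S$, where $\varphi$ is trivial. It also vanishes for $v\notin S\cup\{\mathfrak q\}$, where both factors are unramified. Hence it vanishes at $\mathfrak q$.

At $\mathfrak q$, the first factor is the unramified homomorphism sending $\mathrm{Fr}$ to $M(\mathrm{Fr})\alpha$, whereas $\varphi$ is ramified. Local duality gives $M(\mathrm{Fr})\alpha=0$, and so $\alpha=0$.

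*Step 5: the bound.* Write $\Omega[\Delta]=\Omega[t]/(t^{p^n})$, where $1+t$ is the chosen generator, and put $V_i=V\otimes\Omega[t]/(t^i)$. The connecting map of $0\to V\to V_2\to V\to0$ is, up to sign, cup product with $\varphi$.

By Step 4, the map $H^1(G_{S'},V_i)\to H^1(G_{S'},V)$ is zero for $i=2$. It is then zero for all $2\le i\le p^n$. Since $tV_i\cong V_{i-1}$, the map $H^1(G_{S'},V_{i-1})\to H^1(G_{S'},V_i)$ is surjective. This gives ii). ∎

## 2. Congruences and reduced norms of units

Throughout this chapter we work in Setting A and assume that $\mathcal G=C\times\mathcal P$ is $p$-elementary.

### 2.1. The Möbius–Wall congruences

Let $A\supseteq C\times\Gamma$ be an abelian normal subgroup of $\mathcal G$. The $p$-group $Q=\mathcal G/A$ acts on $A$ by conjugation, and we write $\operatorname{tr}_Q$ for the sum of the conjugates.

Since $\Gamma\cap\mathcal G'=1$, an element of $Q$ which fixes a coset $x\Gamma$ also fixes $x$. So $A/\Gamma$ has a $Q$-stable set of representatives. This set is a basis of $\Lambda(A)$ over $\Lambda(\Gamma)$, and similarly for $\Lambda_\bullet$ and $\Lambda_\wedge$. In each of the three rings we obtain:

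> **(Tr)** A $Q$-invariant element is a trace if and only if its coordinate at each basis element $x$ is divisible by the order of the stabiliser $Q_x$.

In particular, being a trace does not depend on which of the three rings is used.

For $A\le U\le\mathcal G$, the transfer induces a ring homomorphism $\operatorname{ver}_U\colon\Lambda_\bullet(U^{ab})\to\Lambda_\bullet(A)$. Let $\mu_Q$ be the Möbius function of the lattice of subgroups of $Q$, with $\mu_Q(1)=1$. For $z=\Phi_S$, or for a matrix $z$, put
$$W(z)=\sum_{A\le U\le\mathcal G}\mu_Q(U/A)\operatorname{ver}_U(z_U).$$
This element is $Q$-invariant.

**Theorem 2.1** (Ritter–Weiss [RW2, Propositions 5 and 6]). *One has $W(\varepsilon)\in\operatorname{tr}_Q\Lambda_\wedge(A)$ for every $\varepsilon\in\Lambda_\wedge(\mathcal G)^\times$. One also has $W(\Phi_S)\in\operatorname{tr}_Q\Lambda_\bullet(A)$.*

The first statement is algebraic. The second comes from the $q$-expansion principle of Deligne and Ribet. Neither uses $\mu=0$. We need the first for matrices which may fail to be invertible.

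**Lemma 2.2.** *For every $\xi\in M_d(\Lambda_\bullet(\mathcal G))$, one has $W(\xi)\in\operatorname{tr}_Q\Lambda_\bullet(A)$.*

*Proof.* If $\xi$ is invertible, its class in $K_1$ is that of a unit, and Theorem 2.1 applies.

In general, $\xi$ acts modulo $p$ on a finite-dimensional $\mathbb F_p((T))$-vector space, so it has only finitely many eigenvalues there. Thus $\xi+T^i$ is invertible for all large $i$.

The difference $W(\xi+T^i)-W(\xi)$ is a polynomial in the elements $\operatorname{ver}_U(T)^i$, with fixed coefficients and no constant term. Each $\operatorname{ver}_U(T)$ is divisible by $T$. Hence the coordinates of $W(\xi+T^i)$ converge to those of $W(\xi)$ in $(\mathbb Z/|Q|)((T))$. The divisibility conditions in (Tr) pass to the limit. ∎

### 2.2. A criterion

Let $P$ be a finite $p$-group, and let $\mathcal O$ be the ring of integers of a finite unramified extension $E/\mathbb Q_p$.

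Let $f$ be a homomorphism from the virtual characters of $P$ to the units of $\overline{\mathbb Z}_p$, equivariant for the absolute Galois group of $E$. There is a unique element $\log f\in E[\operatorname{Conj}P]$ with $\chi(\log f)=\log f(\chi)$ for all $\chi$. Let $\Psi$ be the Frobenius-semilinear map on $E[\operatorname{Conj}P]$ sending $[g]$ to $[g^p]$.

We use the following results of Oliver, Taylor and Wall [Ol, Theorems 6.2, 6.6 and 7.3].

- **(L1)** The integral logarithm $\mathbf L=(1-\Psi/p)\log$ maps $\operatorname{Det}(\mathcal O[P]^\times)$ onto the kernel of the map $\mathcal O[\operatorname{Conj}P]\to P^{ab}$ given by $\sum a_g[g]\mapsto\prod g^{\operatorname{Tr}a_g}$.
- **(L2)** The kernel of $\mathbf L$ is the torsion subgroup of $\operatorname{Det}(\mathcal O[P]^\times)$. It consists of the elements $\operatorname{Det}(\epsilon g)$, with $\epsilon\in\mathcal O$ a root of unity and $g\in P$.

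By (L2), a torsion element of $\operatorname{Det}(\mathcal O[P]^\times)$ is trivial as soon as it is trivial on linear characters.

The next result follows the inductive strategy of [RW2], in a form which involves only integral group rings.

**Proposition 2.3.** *Let $c\in\mathcal G'\cap Z(\mathcal G)$ have order $p$. Suppose that $u\in Z(\mathcal Q(\mathcal G))^\times$ satisfies the following conditions.*

*a) For every proper subgroup $U\supseteq Z(\mathcal G)$, we have $\operatorname{res}_Uu\in\operatorname{nr}(\Lambda(U)^\times)$.*

*b) For every non-trivial normal subgroup $N$ of $\mathcal G$ contained in $\mathcal G'$, the image of $u$ in $\mathcal Q(\mathcal G/N)$ lies in $\operatorname{nr}(\Lambda(\mathcal G/N)^\times)$. For $N=\langle c\rangle$ this image is $1$.*

*c) For every abelian normal subgroup $A\supseteq Z(\mathcal G)$, we have $u_A-1\in\operatorname{tr}_{\mathcal G/A}\Lambda(A)$.*

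*Then $u\in\operatorname{nr}(\Lambda(\mathcal G)^\times)$.*

*Proof.* Every non-linear irreducible Artin character of $\mathcal G$ is induced from a normal subgroup of index $p$. That subgroup contains the centre, because the character has no zero on the centre. By a) and b), every $j_\chi(u)$ is therefore a unit power series. Let $f(\chi)$ be its constant term.

It suffices to show that $f$ is the Det of a unit on each quotient $\mathcal G/\Gamma^{p^i}$. Indeed, compactness then gives $x\in\Lambda(\mathcal G)^\times$ with $\operatorname{Det}(x)=f$. The power series $j_\chi(x)$ and $j_\chi(u)$ agree at all characters of $\Gamma_K$ of finite order, so $u=\operatorname{nr}(x)$.

Fix $i$ and a character $\eta$ of $C$. Put $P=\mathcal P/\Gamma^{p^i}$ and $\mathcal O=\mathbb Z_p[\eta]$. From now on, write $f$ for the function $\theta\mapsto f(\eta\theta)$ on characters of $P$. We must show that $f\in\operatorname{Det}(\mathcal O[P]^\times)$.

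Two elements of $\mathcal P$ commute if and only if their images in $P$ do. Hence $f$ inherits the analogues of a), b) and c). For a subgroup $U$, let $f_U$ be the element of $E[U^{ab}]$ given by the values of $f$ on characters induced from linear characters of $U$. Put $Z=Z(P)$.

We shall use one observation twice. If $c\in U\le P$ and $h\in\operatorname{Det}(\mathcal O[U]^\times)$ is trivial on characters of $U/\langle c\rangle$, then
$$\log h=\mathbf L(h)\in\mathcal O[\operatorname{Conj}U].\tag{2}$$
This holds because $\Psi$ factors through $E[\operatorname{Conj}(U/\langle c\rangle)]$.

*Step 1: $\log f$ is integral.* Write $\log f=\sum a_g[g]$. For $g\in U\le P$, the formula for induced characters shows that the coefficient of $[g]$ in $\log(\operatorname{res}_Uf)$ is $[C_P(g):C_U(g)]a_g$.

If $g\notin Z$, take $U=C_P(g)$. Then a) and (2) give $a_g\in\mathcal O$.

If $g\in Z$, take $U=Z$. By c), $f_Z\in1+[P:Z]\mathcal O[Z]$. Hence $\log f_Z\in[P:Z]\mathcal O[Z]$, and again $a_g\in\mathcal O$.

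*Step 2: reduction to a function of finite order.* The image of $\log f$ in $\mathcal O[\operatorname{Conj}(P/\langle c\rangle)]$ is zero, and $c\in P'$. By (L1), $\log f=\mathbf L(\operatorname{Det}x)$ for some $x\in\mathcal O[P]^\times$.

Apply (L2) to $P/\langle c\rangle$. After multiplying $x$ by an element $\epsilon g$, we may assume that $\operatorname{Det}x$ is trivial on characters of $P/\langle c\rangle$. By (2), $\log\operatorname{Det}x=\log f$. So $h=f/\operatorname{Det}x$ has finite order and is trivial on characters of $P/\langle c\rangle$. In particular it is trivial on linear characters.

*Step 3: $h=1$.* It is enough to prove that $\operatorname{res}_Uh=1$ for each $U\supseteq Z$ of index $p$. By a) and (L2), it is enough to prove that $h_U=1$.

Suppose that $U$ is non-abelian. By b) with $N=U'$ and (L2), $h$ is trivial on all characters of $P/U'$. Hence $h_U=1$.

Suppose that $U$ is abelian. By (L2), $h_U\in\langle c\rangle$. Lift $x$ to a unit of $\Lambda(\mathcal G)$ whose other $C$-components are $1$, and apply Lemma 2.2 to the preimage of $C\times U$. Since $x$ has image $1$ in $\mathcal O[P^{ab}]$, we obtain
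$$(\operatorname{Det}x)_U\equiv1\pmod{\operatorname{tr}_{P/U}\mathcal O[U]}.$$
By c), $f_U$ satisfies the same congruence. Thus $h_U-1$ is a trace. The coefficient of the identity in a trace is divisible by $p$, which forces $h_U=1$. ∎

## 3. Existence of the zeta element

We argue by induction on
$$\delta(\mathcal G)=|\mathcal G'|\cdot[\mathcal G:Z(\mathcal G)].$$
This number decreases on passing to a proper subgroup containing the centre. It also decreases on passing to the quotient by a non-trivial normal subgroup contained in $\mathcal G'$. It is unchanged by taking the product with a finite abelian group. The last property is what lets us use the extensions of chapter 1 inside the induction.

**Proposition 3.1.** *Setting A, with $\mathcal G=C\times\mathcal P$ $p$-elementary. Let $c\in\mathcal G'\cap Z(\mathcal G)$ have order $p$. Suppose that RW holds for all extensions with $p$-elementary group and smaller $\delta$. Then, after enlarging $S$, there is a discrepancy $u$ which has image $1$ in $\mathcal Q(\mathcal G/\langle c\rangle)$ and satisfies condition c) of Proposition 2.3.*

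*Proof.* Put $m=[\mathcal G:Z(\mathcal G)]$, a power of $p$. Below, $A$ runs over the finitely many abelian normal subgroups containing $Z(\mathcal G)$, and $Q=\mathcal G/A$. Note that $|Q|$ divides $m$.

*Step 1: choices.* Let $e$ be a primitive idempotent of $\mathbb Z_p[C]$, and let $k$ be the residue field of $e\mathbb Z_p[C]$. The character $\eta\colon\mathcal G\to C\to k^\times$ puts us in Setting B. This defines $\Omega$, $\rho$ and $r$.

The kernel $\mathfrak m_A$ of $\rho\colon e\Lambda_\bullet(A)\to\Omega$ is generated by $p$ and the elements $h-1$ with $h\in A\cap H\cap\mathcal P$. It is nilpotent modulo $p$, and the quotient by it is a field. So $e\Lambda_\bullet(A)$ is local with maximal ideal $\mathfrak m_A$. Choose $\nu\ge1$ such that
$$\mathfrak m_A^\nu\subseteq m\cdot e\Lambda_\bullet(A)\quad\text{for all }A.$$

Next choose $n$ with $p^n>(r+1)\nu m^2$. Take $K'$ and $\Delta$ from Proposition 1.1. Do this for every $e$, and then enlarge $S$ so that part ii) of that proposition applies for every $e$ with $S'=S$.

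Now fix $e$. The field $K'$ is totally real. It is linearly disjoint from $L_\infty$, as one sees from the ramification at $\mathfrak q$. Thus $L_\infty K'/K$ has group $\tilde{\mathcal G}=\mathcal G\times\Delta$. Let $a$ be a matrix as in Lemma 0.1 for this extension.

By hypothesis, RW holds for $\tilde{\mathcal G}/\langle c\rangle$. Units lift from $\Lambda(\tilde{\mathcal G}/\langle c\rangle)$ to $\Lambda(\tilde{\mathcal G})$. So there is a $v\in\Lambda(\tilde{\mathcal G})^\times$ such that
$$\xi=a\cdot\operatorname{diag}\big(v(\gamma-1)^{-1},1,\dots,1\big)\in M_d(\Lambda_\bullet(\tilde{\mathcal G}))$$
gives a discrepancy $\tilde u=\Phi_S/\operatorname{nr}(\xi)$ with image $1$ in $\mathcal Q(\tilde{\mathcal G}/\langle c\rangle)$.

*Step 2: a congruence with an unwanted factor.* Put $\tilde A=A\times\Delta$, and let $\tilde A\le U\le\tilde{\mathcal G}$. By (F1) and (F2), $\tilde u_U$ is a unit of $\Lambda(U^{ab})$. By the choice of $v$, it lies in $1+(c-1)\Lambda(U^{ab})$.

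If $U\neq\tilde A$, then $\operatorname{ver}_U(c)=c^{[U:\tilde A]}=1$, and hence $\operatorname{ver}_U(\tilde u_U)=1$. Since $\Phi_U=\tilde u_U\xi_U$, Theorem 2.1 and Lemma 2.2 give
$$(\tilde u_{\tilde A}-1)\,\xi_{\tilde A}=W(\Phi_S)-W(\xi)\in\operatorname{tr}_Q\Lambda_\bullet(\tilde A).\tag{3}$$

*Step 3: the order of vanishing of that factor.* Extend $\rho$ to $\tilde\rho\colon\Lambda_\bullet(\tilde{\mathcal G})\to\Omega[\Delta]=\Omega[t]/(t^{p^n})$.

Homomorphisms $Y_S/\Lambda(\tilde{\mathcal G})y\to V\otimes\Omega[\Delta]$ are the same as cocycles on $G_S$ which vanish at $\tilde\gamma$. Since $\tilde\rho(\gamma-1)$ is invertible, each cohomology class contains exactly one such cocycle.

By Proposition 1.1, the kernel of $\tilde\rho(a)$ on column vectors therefore has $\Omega$-dimension $r'\le r$. The Smith normal form shows that $\det\tilde\rho(a)$ is a unit times $t^{r'}$.

The representation induced from $\tilde\rho|_{\tilde A}$ is $\tilde\rho\otimes\mathbb F_p[Q]$. As $Q$ is a $p$-group, it has a filtration with $|Q|$ graded pieces, all equal to $\tilde\rho$. Hence $\tilde\rho(\xi_{\tilde A})$ is a unit times $t^D$, where $D=r'|Q|\le rm$.

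In other words, write
$$e\xi_{\tilde A}=\sum_{0\le i<p^n}b_it^i,\qquad b_i\in(e\Lambda_\bullet(A))^Q.$$
Then $b_i\in\mathfrak m_A$ for $i<D$, and $b_D$ is a unit.

*Step 4: cancellation.* Consider the commutative ring
$$R=(e\Lambda_\bullet(A))^Q\big/\operatorname{tr}_Q\big(e\Lambda_\bullet(A)\big).$$
It is killed by $m$, and the analogous ring for $\tilde A$ is $R[\Delta]$.

Put $N=p^n/m$, so that $N>D\nu$. The coefficient $\binom{p^n}{i}$ is divisible by $m$ for $0<i<N$. Hence $R[t]/(t^N)$ is a quotient of $R[\Delta]$.

In this quotient, $e\xi_{\tilde A}=w+t^Dw'$, where $w=\sum_{i<D}b_it^i$ and $w'$ is a unit. The choice of $\nu$ gives $w^\nu=0$. So $e\xi_{\tilde A}$ divides $t^{D\nu}$, and (3) yields
$$e(\tilde u_{\tilde A}-1)\,t^{D\nu}=0\quad\text{in }R[t]/(t^N).$$
Since $N>D\nu$, the constant term of $e(\tilde u_{\tilde A}-1)$ vanishes in $R$.

Let $u^{(e)}$ be the image of $\tilde u$ in $\mathcal Q(\mathcal G)$. It is a discrepancy for $(L_\infty/K,S)$ with image $1$ in $\mathcal Q(\mathcal G/\langle c\rangle)$. We have shown that $e(u^{(e)}_A-1)$ is a trace in $\Lambda_\bullet(A)$ for every $A$. By (Tr), it is a trace in $\Lambda(A)$.

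Finally, $\Lambda(\mathcal G)=\prod_ee\Lambda(\mathcal G)$. Therefore $u=\sum_eeu^{(e)}$ is again a discrepancy, and it has the required properties. ∎

**Theorem 3.2.** *Setting A. The assertion RW$(L_\infty/K)$ holds.*

*Proof.* By (F3) we may assume that $\mathcal G$ is $p$-elementary. We use induction on $\delta(\mathcal G)$, over all base fields simultaneously. The abelian case is (F2).

Otherwise $\mathcal G'$ is a non-trivial finite normal subgroup of $\mathcal P$, so it contains a central element $c$ of order $p$. Take $S$ and $u$ from Proposition 3.1. The remaining hypotheses of Proposition 2.3 hold by (F1) and the induction hypothesis. Hence $u\in\operatorname{nr}(\Lambda(\mathcal G)^\times)$. This proves RW for the enlarged set $S$, and so for every $S$. ∎

## 4. Uniqueness of the zeta element

In this chapter $p$ is any prime and $\mathcal G$ is as in Theorem B. We omit $\mathcal G$ from the notation for its rings and put $\mathcal Q_\wedge=\Lambda_\wedge[1/p]$. We first show that $SK_1(\mathcal Q_\wedge)=0$. We then return to $\mathcal Q$ by Weierstrass division.

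### 4.1. The completed algebra

The algebra $\mathcal Q_\wedge$ is semisimple. The centres of its simple components are finite extensions of $\Lambda_\wedge(\Gamma)[1/p]$. They are two-dimensional local fields: complete discretely valued fields of characteristic zero whose residue field is finite over $\mathbb F_p((T))$. We use three facts about such fields $F$.

- **(B1)** There are isomorphisms $\operatorname{inv}\colon H^3(F,\mathbb Q/\mathbb Z(2))\to\mathbb Q/\mathbb Z$ compatible with corestriction. Sending $[D]$ to $\chi_D=\operatorname{inv}(\,\cdot\cup[D])$ defines an injective homomorphism $\operatorname{Br}(F)\to\operatorname{Hom}(F^\times,\mathbb Q/\mathbb Z)$. This is Kato's duality [Kat].
- **(B2)** Index equals exponent in $\operatorname{Br}(F)$. This follows from the criterion in [Ch]: the residue field is a local field, hence quasilocal, and has degree $p$ over its subfield of $p$-th powers.
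- **(B3)** If $D$ has prime index, then $a\in F^\times$ is a reduced norm if and only if $a\cup[D]=0$ [MS, Theorem 12.2].

The first step below recovers a description of reduced norms due to Kato. The second is Wang's inductive argument [Wa].

**Proposition 4.1.** *If $D$ is a central division algebra over such a field $F$, then $SK_1(D)=0$.*

*Proof.* By primary decomposition, we may assume that $D$ has index $\ell^s$ for a prime $\ell$. Both steps use induction on $s$, over all $F$. The case $s=0$ is trivial.

*Step 1: every $a\in\ker\chi_D$ is a reduced norm.* By (B2), the class $\ell^{s-1}[D]$ has index $\ell$. By (B3), $a=N_{F_1/F}(b)$ for some $b$ in a field $F_1$ of degree $\ell$ which splits this class.

The algebra $D_{F_1}$ has exponent, and so index, at most $\ell^{s-1}$. Moreover $\chi_{D_{F_1}}(b)=\chi_D(a)=0$. By induction, $b$ is a reduced norm from $D_{F_1}$. Its norm $a$ is therefore a reduced norm from $D$.

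*Step 2.* Let $x\in D$ have reduced norm $1$, and choose a maximal subfield containing it. Extensions of $F$ of degree prime to $\ell$ induce injections on $SK_1(D)$. Using a Sylow subgroup of the Galois group of the normal closure, we may thus assume that the maximal subfield contains a cyclic extension $F_1/F$ of degree $\ell$. Let $\sigma$ generate its Galois group.

The centraliser $D_1$ of $F_1$ contains $x$. It has index $\ell^{s-1}$ and is Brauer equivalent to $D_{F_1}$. By Hilbert's Theorem 90, $\operatorname{nr}_{D_1}(x)=\sigma(b)/b$ for some $b\in F_1^\times$.

The character $\chi_{D_1}$ has order $\ell^{s-1}$. Its restriction to $F^\times$ is $\ell\chi_D$, which has the same order by (B1) and (B2). After multiplying $b$ by an element of $F^\times$, we may therefore assume that $\chi_{D_1}(b)=0$. By Step 1, $b=\operatorname{nr}_{D_1}(w)$ for some $w\in D_1^\times$.

Choose $g\in D^\times$ inducing $\sigma$ on $F_1$. Then $[g,w]$ lies in $D_1$ and has reduced norm $\sigma(b)/b$ there. By induction, $x[g,w]^{-1}$ is a product of commutators in $D_1^\times$. ∎

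### 4.2. Descent from the completion

**Lemma 4.2.** *If $x\in1+p^2\Lambda$ has reduced norm $1$, then $x$ is a product of commutators in $\Lambda^\times$.*

*Proof.* Let $g_1,\dots,g_m$ represent $\mathcal G/\Gamma$. Let $J$ be the compact set of sums $\sum_i(g_iy_ig_i^{-1}-y_i)$ with $y_i\in\Lambda$. In each finite quotient $\mathbb Z_p[G]$ of $\Lambda$, the image of $J$ is the common kernel of all characters of $G$. By compactness, $J$ is the common kernel of all Artin characters on $\Lambda$.

Suppose that $1+p^kw$ has reduced norm $1$, where $k\ge2$ and $w\in\Lambda$. Then $p^{-k}\log(1+p^kw)$ lies in $J$. Hence $w\in J+p\Lambda$.

Now suppose that
$$x=(1+p^kw)\prod_i[g_i,v_i],\qquad v_i\in1+p^2\Lambda.$$
This holds for $k=2$ with all $v_i=1$. Write $w\equiv\sum_i(g_iy_ig_i^{-1}-y_i)$ modulo $p$, and replace $v_i$ by $v_i(1+p^ky_i)$. We obtain an expression of the same kind with $k+1$ in place of $k$. The $v_i$ converge $p$-adically, and in the limit $x=\prod_i[g_i,v_i]$. ∎

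The next proof uses the characteristic endomorphism of a module. The same construction underlies the splitting theorem of Schneider and Venjakob [SV].

**Lemma 4.3.** *If $x\in1+p^2\Lambda_\bullet$ has reduced norm $1$, then its class in $K_1(\mathcal Q)$ is trivial.*

*Proof.* Write $\mathcal G=H\rtimes\overline{\langle\gamma\rangle}$. The ring $\Lambda_\bullet$ does not depend on $\Gamma$, so we may take $\Gamma\subseteq\overline{\langle\gamma\rangle}$. Then $x=gs^{-1}$, where $s\in\Lambda(\Gamma)$ is a distinguished polynomial in $\gamma-1$ and $g\in s+p^2\Lambda$. Let $d$ be the degree of $s$ in $\gamma$. We may assume that $d\ge1$.

*Step 1: division.* Put $\Lambda_{<d}=\bigoplus_{0\le i<d}\mathbb Z_p[H]\gamma^i$. By ordinary Weierstrass division, the map
$$\Lambda\oplus\Lambda_{<d}\to\Lambda,\qquad(q,w)\mapsto qs+w$$
is bijective. By $p$-adic completeness, it remains bijective when $s$ is replaced by $g$.

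So $s=qg+w$, with $q\in1+p^2\Lambda$ and $w\in p^2\Lambda_{<d}$. The element $f=qg=s-w$ is a monic polynomial in $\gamma$ of degree $d$. Both $\Lambda/\Lambda f=\Lambda/\Lambda g$ and $\Lambda/\Lambda s$ are free over $\mathbb Z_p[H]$, with basis $1,\gamma,\dots,\gamma^{d-1}$.

*Step 2: composition factors.* The ring $\Lambda[1/p]$ is separable over the principal ideal domain $\Lambda(\Gamma)[1/p]$, because $[\mathcal G:\Gamma]$ is invertible in it. It is therefore an Azumaya algebra over its centre, and that centre is a product of Dedekind domains.

Above each maximal ideal of the centre there is exactly one simple module. Its multiplicity in $(\Lambda/\Lambda g)[1/p]$ is determined by the valuation of $\operatorname{nr}(g)$ at that ideal. Since $\operatorname{nr}(g)=\operatorname{nr}(s)$, the modules $(\Lambda/\Lambda f)[1/p]$ and $(\Lambda/\Lambda s)[1/p]$ have the same composition factors.

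*Step 3: comparison in $K_1$.* For a $\Lambda[1/p]$-module $M$ of finite dimension over $\mathbb Q_p$, define an endomorphism of $\mathcal Q\otimes_{\mathbb Q_p[H]}M$ by
$$\theta_M(\lambda\otimes v)=\lambda\otimes v-\lambda\gamma^{-1}\otimes\gamma v.$$
This construction is exact in $M$, since $\mathbb Q_p[H]$ is semisimple. If $\theta_M$ is invertible, then so are the endomorphisms attached to the composition factors of $M$. In that case $[\theta_M]\in K_1(\mathcal Q)$ depends only on these factors.

Take $M=(\Lambda/\Lambda f)[1/p]$, where $f=\gamma^d+\sum_{i<d}f_i\gamma^i$. In the basis $e_i=\gamma^{-i}\otimes\gamma^i$ we have
$$\theta_M(e_i)=e_i-e_{i+1}\quad(i<d-1),\qquad\theta_M(e_{d-1})=e_{d-1}+\sum_{i<d}\gamma^{-d}f_i\gamma^ie_i.$$
Elementary operations reduce this matrix to $\operatorname{diag}(1,\dots,1,\gamma^{-d}f)$. So $\theta_M$ is invertible, with class $[\gamma^{-d}f]$.

The same computation applies to $s$. Step 2 now gives $[f]=[s]$, and hence $[x]=[q]^{-1}$. In particular $\operatorname{nr}(q)=1$, and $[q]$ is trivial by Lemma 4.2. ∎

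*Proof of Theorem B.* Let $x\in\mathcal Q^\times$ have reduced norm $1$. By Proposition 4.1, it is a finite product of commutators in $\mathcal Q_\wedge^\times$.

The group $\mathcal Q^\times$ is $p$-adically dense in $\mathcal Q_\wedge^\times$. Approximating the entries of these commutators, we find a product $x'$ of commutators in $\mathcal Q^\times$ with
$$xx'^{-1}\in(1+p^2\Lambda_\wedge)\cap\mathcal Q=1+p^2\Lambda_\bullet.$$
By Lemma 4.3, the class of $x$ is trivial. ∎

Theorem A follows from Theorem 3.2 and Theorem B.

## 5. Consequences for existing conjectures

### 5.1. The conjecture of Mejías Gil

**Corollary 5.1.** *i) The conjectures eMC and eMC$^u$ of [MG] are equivalent for every extension for which they are formulated.*

*ii) Let $p$ be odd and $K$ totally real. Let $L/K$ be a finite Galois extension, where $L$ is a CM field containing $\mu_p$. Then the Main Conjecture on minus parts eMC$^-(L_\infty/K,S)$ holds, and its zeta element is unique.*

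*Proof.* As noted in [MG], eMC$^u$ is eMC together with the injectivity of the reduced norm. Theorem B therefore gives i), and also the uniqueness in ii). The comparison theorem in the last chapter of [MG] states that eMC$^-(L_\infty/K,S)$ is equivalent to RW$(L_\infty^+/K)$. The latter is Theorem 3.2. ∎

### 5.2. Lie extensions of higher dimension

The definitions of $Y_S$, $\mathcal T_S^\bullet$, $y$ and $j_\chi(a)$ make sense when $\mathcal G$ is a compact $p$-adic Lie group of any dimension.

**Corollary 5.2.** *Let $p$ be odd. Let $L_\infty/K$ be a totally real $p$-adic Lie extension which contains $K_\infty$ and is unramified outside $S$. Then $Y_S/\Lambda(\mathcal G)y$ is the cokernel of an injective square matrix $a$ over $\Lambda(\mathcal G)$ such that*
$$j_\chi(a)=j_\chi(\gamma-1)\,j_\chi(\Phi_S)\quad\text{for every Artin character }\chi.$$
*Here $j_\chi(\Phi_S)$ is computed in any one-dimensional subextension containing $K_\infty$ through which $\chi$ factors.*

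*Proof.* Let $N$ run over the open pro-$p$ subgroups of $\operatorname{Gal}(L_\infty/K_\infty)$ which are normal in $\mathcal G$. Up to a shift, $\mathcal T_S^\bullet$ computes the homology of $G_S$ with coefficients in $\Lambda(\mathcal G)$. It is perfect, and its formation commutes with derived base change to $\Lambda(\mathcal G/N)$ [FK, 1.6.5]. The same therefore holds for $Y_S/\Lambda(\mathcal G)y$.

The kernel of $\Lambda(\mathcal G)\to\Lambda(\mathcal G/N)$ lies in the radical. By Lemma 0.1 for one $N$, a minimal projective resolution of $Y_S/\Lambda(\mathcal G)y$ has length at most one and isomorphic terms. Adding a projective summand to both terms gives a square matrix $a_0$.

For each $N$, consider the units $v\in\Lambda(\mathcal G)^\times$ such that $a_0\operatorname{diag}(v,1,\dots,1)$ satisfies the formula for all characters of $\mathcal G/N$. They form a closed set, which is non-empty by Theorem 3.2. These sets shrink with $N$, so by compactness they have a common element. ∎

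Suppose that $X_S$ is torsion for the Ore set $S^*$ of [CFKSV], as the formulation of the Main Conjecture in that framework requires. Then $[a][\gamma-1]^{-1}\in K_1(\Lambda(\mathcal G)_{S^*})$ is a zeta element. This gives the existence theorem of [Kak] without the hypothesis $\mu=0$.

### 5.3. The equivariant Tamagawa Number Conjecture

Let $L/K$ be as in Theorem C, with group $G$ and complex conjugation $\tau$. Fix an isomorphism $\mathbb C\cong\mathbb C_p$, and let $R^-(G)$ be the group of totally odd virtual characters. The minus $p$-part of the eTNC [BF1, BF2] asserts the vanishing of a class
$$T\Omega(L/K)_p^-\in\operatorname{Hom}(R^-(G),\mathbb C_p^\times)\big/\operatorname{Det}\big((\mathbb Z_p[G]^-)^\times\big).$$

Up to sign, this class is represented by the function which sends $\chi$ to $L_S^*(\check\chi,0)$ divided by a determinant. That determinant is the one, at $\chi$, of the complex $R\Gamma(\mathcal O_{L,S},\mathbb Z_p(1))^-[1]$ trivialised by the Dirichlet regulator.

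The class is compatible with quotients, and with restriction to subgroups containing $\tau$. It vanishes for abelian $G$, by Bullach, Burns, Daoud and Seo [BBDS]; see also Dasgupta, Kakde and Silliman [DKS]. These two works are used only in the following proof, where they take care of the trivial zeros.

*Proof of Theorem C.* We may enlarge $L$ and assume that $\mu_p\subset L$. Let $L_n$ be the layers of its cyclotomic $\mathbb Z_p$-extension $L_\infty$. Put $G_n=\operatorname{Gal}(L_n/K)$ and $\mathcal G=\operatorname{Gal}(L_\infty/K)$.

*Step 1: characters without trivial zeros.* By Theorem 3.2 for $L_\infty^+/K$, we can choose $a$ in Lemma 0.1 with $\operatorname{nr}(a)=\Phi_S\operatorname{nr}(\gamma-1)$.

The map $g\mapsto g^\#=\chi_{\rm cyc}(g)g^{-1}$ induces an anti-isomorphism from $\Lambda(\mathcal G)^+$ to $\Lambda(\mathcal G)^-$. On matrices we combine it with transposition. Dualising $\mathcal T_S^\bullet$ along this map turns homology into cohomology. The result is a complex of free $\Lambda(\mathcal G)^-$-modules whose base change to $G_n$ represents $R\Gamma(\mathcal O_{L_n,S},\mathbb Z_p(1))^-[1]$.

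By the proof of Lemma 0.1, this complex has a subcomplex given by $a^\#$ in degrees $0,1$. The quotient is given by $(\gamma-1)^\#$ in degrees $-1,0$. Let $f_n$ be the representative of $T\Omega(L_n/K)_p^-$ defined by these bases.

Let $\chi$ be induced from a totally odd linear character of a subgroup containing $\tau$, and suppose that $L_S(\check\chi,0)\neq0$. The complex is acyclic at $\chi$, so no regulator occurs. Its determinant is
$$\frac{\operatorname{Det}(a^\#)(\chi)}{\operatorname{Det}((\gamma-1)^\#)(\chi)}=L_{p,S}(\check\chi\omega,0)=L_S(\check\chi,0).$$
Thus $f_n(\chi)=1$.

*Step 2: passage to the limit.* Fix a subgroup $U\le G$ containing $\tau$ and an odd linear character $\lambda$ of $U$. Put $F=L^U$, and let $F_n\subseteq L_n$ be the $n$-th layer of its cyclotomic $\mathbb Z_p$-extension.

By the abelian case, there is an element $y_n\in\mathbb Z_p[\lambda][\operatorname{Gal}(F_n/F)]$ with
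$$\psi(y_n)=f_n(\operatorname{ind}(\lambda\psi))$$
for every character $\psi$ of $\operatorname{Gal}(F_n/F)$.

Finite places are finitely decomposed in $F_\infty$. So there is an $n_0$, independent of $n$, such that $\lambda\psi$ is non-trivial on every decomposition group above $S$ whenever $\psi$ has order greater than $p^{n_0}$. For these $\psi$, Step 1 gives $\psi(y_n)=1$.

It follows that, for $n\ge n_0$, the element $y_n-1$ is an integral multiple of the norm element of $\operatorname{Gal}(F_n/F_{n_0})$. Taking augmentations gives
$$f_n(\operatorname{ind}\lambda)\equiv1\pmod{p^{n-n_0}}.$$

By Brauer induction, the characters $\operatorname{ind}\lambda$ generate $R^-(G)$. Hence the restrictions of the $f_n$ to $R^-(G)$ converge to $1$. They all represent $T\Omega(L/K)_p^-$, so they lie in a single coset of the compact group $\operatorname{Det}((\mathbb Z_p[G]^-)^\times)$. This coset is closed, and therefore contains $1$. ∎

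## Bibliography

[BBDS] D. Bullach, D. Burns, A. Daoud, S. Seo, *Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems*, arXiv:2111.14689.

[BF1] D. Burns, M. Flach, *On Galois structure invariants associated to Tate motives*, Amer. J. Math. 120 (1998).

[BF2] D. Burns, M. Flach, *Tamagawa numbers for motives with (non-commutative) coefficients*, Doc. Math. 6 (2001).

[CFKSV] J. Coates, T. Fukaya, K. Kato, R. Sujatha, O. Venjakob, *The $GL_2$ main conjecture for elliptic curves without complex multiplication*, Publ. Math. IHÉS 101 (2005).

[Ch] I. D. Chipchakov, *Henselian discrete valued stable fields*, Turkish J. Math. 46 (2022).

[DK] S. Dasgupta, M. Kakde, *On the Brumer–Stark conjecture*, Ann. of Math. 197 (2023).

[DKS] S. Dasgupta, M. Kakde, J. Silliman, *On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field*, arXiv:2312.09849.

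[FK] T. Fukaya, K. Kato, *A formulation of conjectures on $p$-adic zeta functions in non-commutative Iwasawa theory*, Proc. St. Petersburg Math. Soc. XII (2006).

[JN1] H. Johnston, A. Nickel, *Hybrid Iwasawa algebras and the equivariant Iwasawa main conjecture*, arXiv:1408.4934.

[JN2] H. Johnston, A. Nickel, *An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications*, arXiv:2010.03186.

[Kak] M. Kakde, *The main conjecture of Iwasawa theory for totally real fields*, Invent. Math. 193 (2013).

[Kat] K. Kato, *A generalization of local class field theory by using $K$-groups I, II*, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 26 (1979) and 27 (1980).

[KN] D. Kriz, A. C. Nordentoft, *Horizontal $p$-adic $L$-functions*, preprint.

[Ku] A. Kumar, *Horizontal Iwasawa theory and applications*, arXiv:2612.08228.

[La] I. Lau, *When do reduced Whitehead groups of Iwasawa algebras vanish? A reduction step*, J. Pure Appl. Algebra 216 (2012).

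[MG] A. Mejías Gil, *A Main Conjecture in non-commutative Iwasawa theory*, dissertation, arXiv:2211.03406.

[MS] A. S. Merkurjev, A. A. Suslin, *$K$-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

[Ne] J. Nekovář, *Selmer complexes*, Astérisque 310 (2006).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of number fields*, 2nd ed., Springer, 2008.

[Ol] R. Oliver, *Whitehead groups of finite groups*, Cambridge University Press, 1988.

[RW1] J. Ritter, A. Weiss, *Toward equivariant Iwasawa theory II*, Indag. Math. 15 (2004).

[RW2] J. Ritter, A. Weiss, *On the "main conjecture" of equivariant Iwasawa theory*, J. Amer. Math. Soc. 24 (2011). Numbering follows arXiv:1004.2578. The underlying analytic congruence is in arXiv:1001.2091.

[RW3] J. Ritter, A. Weiss, *On uniqueness in equivariant Iwasawa theory*, arXiv:2608.22601.

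[SV] P. Schneider, O. Venjakob, *A splitting for $K_1$ of completed group rings*, Comment. Math. Helv. 88 (2013).

[Wa] S. Wang, *On the commutator group of a simple algebra*, Amer. J. Math. 72 (1950).

[Wi1] A. Wiles, *The Iwasawa conjecture for totally real fields*, Ann. of Math. 131 (1990).

[Wi2] A. Wiles, *On a conjecture of Brumer*, Ann. of Math. 131 (1990).

[Wit] M. Witte, *On a localisation sequence for the $K$-theory of skew power series rings*, J. K-Theory 11 (2013).
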